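# Hall-Littlewood-PushTASEP and KPZ universality of cascading exclusion processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider exclusion processes on $\mathbb Z$ in which every particle jumps at rate $p(g)$ to the $g$-th vacant site on its right. Geometric $p$ gives the Hall-Littlewood-PushTASEP (HL-PushTASEP). For general $p$ no exact solution is known. For every $p$ with an exponential moment we prove convergence to the KPZ fixed point from general initial data, and convergence to the directed landscape. From step Bernoulli data, the height function at any time can be coupled with that of PushTASEP so that the expected difference at every site is bounded by a constant. The limit theorems also cover HL-PushTASEP at time $n$ with parameter $b\to1$, provided $1-b\gg n^{-1/3}\log n$.

## 1. Introduction

We study a family of totally asymmetric particle systems which we call *cascading exclusion processes*. Fix rates $p(1),p(2),\dots$. At rate $p(g)$ a particle starts moving to the right. If it meets another particle, it takes that particle's place and the other one moves on. The cascade ends on the $g$-th vacant site. When $p$ is concentrated at $1$ this is PushTASEP. When $p$ is geometric it is the HL-PushTASEP of Ghosal [G], a continuous time limit of the stochastic six vertex model (see also [BBW]).

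The main theorem of [G] concerns the height of HL-PushTASEP at one point, for step Bernoulli initial data. The limit law is $F_{GUE}$, $F_{GOE}^2$ or Gaussian, according to the density. Much more is now known for solvable models. Aggarwal, Corwin and Hegde [ACH1, ACH2] proved that ASEP and the stochastic six vertex model, with fixed parameters, converge to the directed landscape [DOV] and to the KPZ fixed point [MQR]. Their method rests on the Yang-Baxter equation. They expect it to apply to degenerations of such models, and HL-PushTASEP with fixed $b$ is one of these.

Far less is known without solvability. Quastel and Sarkar [QS] compared other exclusion processes with TASEP, and Dauvergne and Zhang [DZ] upgraded this to landscape convergence. As explained in [DZ, Section 1.2], these non-integrable results need a regime which perturbs off TASEP, and random initial data.

We prove the full KPZ limit for every fixed $p$ with an exponential moment, for example for jumps to the second vacant site. There is no small parameter, and deterministic initial data such as step and flat are allowed. We also let $p$ vary with the scaling parameter, and we prove a comparison at order one. To our knowledge these last two statements are new even for HL-PushTASEP.

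The proof rests on one inequality. Suppose that the initial density increases from left to right. If $p$ is spread out in the convex order, keeping its mean, then the whole height function decreases stochastically. Any $p$ with an exponential moment lies between a point mass and a geometric law in this order, so the process is trapped between PushTASEP and HL-PushTASEP. An exact formula shows that the mean heights of these two differ by at most a constant.

Several ingredients come from earlier work. Propagating a monotone density in order to compare two dynamics is the idea of the Peres-Winkler censoring inequality [PW] and of the comparison inequalities of Fill and Kahn [FK]. Interpolation between generators is also the starting point of [QS]. The exact input is due to Borodin [Bor] and Borodin, Bufetov and Wheeler [BBW], with two-sided data as in [Agg, BMP]. Conditioning a random walk to resemble given initial data is taken from [ACH2]. The blocking measure argument of Appendix B is of the kind used in [BS, DH, ACH2]. Appendix C follows Rains [R] and Emrah, Janjigian and Seppäläinen [EJS].

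### Outline

Section 2 defines the model and states the results. Section 3 proves the comparison inequality and the order one coupling. Section 4 contains the asymptotics. Three computations for the two solvable models are placed in the appendices.

## 2. Model and main results

### 2.1. Cascading exclusion processes on $\mathbb Z$

A *height function* is a map $H:\mathbb Z\to\mathbb Z$ with increments in $\{0,1\}$. The site $x$ is a hole if $H(x)-H(x-1)=1$, and holds a particle otherwise. As in [G], all sufficiently negative sites are holes. The particle at $y$ has *label* $y-H(y)$, so labels increase by one from left to right. If $H(x)=x$ far to the left, then $N_x=x-H(x)$ counts the particles in $(-\infty,x]$.

Moving the particle at $y$ to the $g$-th hole on its right turns $H$ into
$$H^{y,g}(x)=H(x)+\mathbf 1\{x\ge y,\ H(x)<H(y)+g\}.\tag{2.1}$$
The same formula is used when there is no such hole. Let $p:\mathbb Z_{\ge1}\to[0,\infty)$ satisfy $\sum_g g\,p(g)=1$, which only fixes the unit of time. Attach an independent Poisson clock of rate $p(g)$ to every pair $(k,g)$. When it rings, apply (2.1) to the particle with label $k$, if there is one. We call the result $H_t$ the *$p$-process*. Its restriction to $(-\infty,L]$ is a finite Markov chain, so it is well defined. Using the same clocks for different initial data gives the *label coupling*.

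### 2.2. Connection with HL-PushTASEP

For $b\in[0,1)$ let $p_b(g)=(1-b)^2b^{g-1}$. In the $p_b$-process each particle is activated at rate $1-b$, and each hole stops the cascade with probability $1-b$. This is the HL-PushTASEP of [G], run at speed $1-b$. The $p_0$-process is PushTASEP.

Put $\bar p(k)=\sum_{g\ge k}p(g)$ and $T_p(k)=\sum_{j>k}\bar p(j)=\sum_g(g-k)_+\,p(g)$. Then $T_{p_b}(k)=b^k$.

**Definition 2.1.** We call $p$ *$b$-dominated* if $T_p(k)\le b^k$ for all $k\ge1$. We set
$$K_b=\frac2{1-b}\Big(1+\log\frac1{1-b}\Big).$$

Every $p$ with an exponential moment is $b$-dominated for some $b<1$, because $T_p(k)<1$ for $k\geq 1$ and $T_p$ decays exponentially.

### 2.3. Main Results

Step Bernoulli data with density $\varrho\in(0,1]$ means that $H_0(0)=0$, the sites $x\le0$ are empty, and the sites $x\ge1$ are occupied independently with probability $\varrho$.

**Theorem 2.2.** *Let $p$ be $b$-dominated and start from step Bernoulli data. For each $t\ge0$ the height functions of the $p_b$-, $p$- and $p_0$-processes at time $t$ can be coupled so that*
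$$H_t^{p_b}\le H^p_t\le H^{p_0}_t,\qquad \mathbb E\big[H_t^{p_0}(x)-H_t^{p_b}(x)\big]\le K_b\quad\text{for all }x.$$

Let $\mathcal L$ be the directed landscape, a random continuous function on $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$. The KPZ fixed point started from $f$ is
$$\mathfrak h_tf(y)=\sup_x\,[f(x)+\mathcal L(x,0;y,t)].$$
We use the symmetries, independent increments and composition law of $\mathcal L$. We also use the bound [DOV, Corollary 10.7]: for $q=(x,s;y,t)$,
$$\Big|\mathcal L(q)+\frac{(x-y)^2}{t-s}\Big|\le \mathsf C\,(t-s)^{1/3}\log^{4/3}\frac{2(|q|+2)}{t-s}\,\log^{2/3}(|q|+2),\tag{2.2}$$
where the random constant $\mathsf C$ has all moments. If $f\not\equiv-\infty$ grows at most linearly, (2.2) confines the supremum to a compact set, and $\mathfrak h_tf(y)$ is continuous in $t>0$ and $y$.

Fix $\rho\in(0,1)$ and put
$$r_*=\frac\rho{1-\rho},\qquad v=\frac1{(1-\rho)^2},\qquad\sigma=\frac{\rho^{2/3}}{(1-\rho)^{1/3}},\qquad\xi=\frac{2\rho^{1/3}}{(1-\rho)^{5/3}}.$$
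Interpolate $H$ linearly and define
$$h_n(t,x)=\frac{H_{nt}(X)-(1-\rho)X-r_*nt}{\sigma n^{1/3}},\qquad X=vnt+\xi n^{2/3}x.\tag{2.3}$$
The initial data may depend on $n$. We write $f_n=h_n(0,\cdot)$.

**Definition 2.3.** Let $f:\mathbb R\to[-\infty,\infty)$ be upper semicontinuous, with $f\not\equiv-\infty$. We write $f_n\to f$ if:

1. $\limsup f_n(x_n)\le f(x)$ whenever $x_n\to x$;
2. for every $x$ there are $x_n\to x$ with $f_n(x_n)\to f(x)$;
3. for some $A\ge1$, $f_n(x)\le A(1+|x|)$ for all $n$ and $x$.

The leftmost particle may be arbitrarily far away. In the next two theorems the rates $p=p^{(n)}$ may also depend on $n$, subject to
$$p^{(n)}\text{ is }b_n\text{-dominated},\qquad K_{b_n}=o(n^{1/3}).\tag{2.4}$$
This holds for any fixed $p$ with an exponential moment. It also holds for $p_{b_n}$ when $(1-b_n)n^{1/3}/\log n\to\infty$.

**Theorem 2.4.** *Assume (2.4) and $f_n\to f$. For all $0<t_1<\dots<t_m$,*
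$$\big(h_n(t_1,\cdot),\dots,h_n(t_m,\cdot)\big)\Rightarrow\big(\mathfrak h_{t_1}f,\dots,\mathfrak h_{t_m}f\big)$$
*in the topology of uniform convergence on compact sets.*

By Skorokhod's representation, the theorem extends to random initial data, independent of the clocks, which converge in law with a tight constant $A$.

**Corollary 2.5.** *Let $p$ have an exponential moment, and start from step Bernoulli data with density $\varrho$. Fix $\nu>1$ and put $m_\nu=(\sqrt\nu-1)^2$ and $\sigma_\nu=\nu^{-1/6}(\sqrt\nu-1)^{2/3}$. As $t\to\infty$:*

*(a) if $\varrho>1-\nu^{-1/2}$, the law of $(m_\nu t-N_{\nu t}(t))/(\sigma_\nu t^{1/3})$ tends to $F_{GUE}$;*

*(b) if $\varrho=1-\nu^{-1/2}$, it tends to $F^2_{GOE}$;*

*(c) if $\varrho<1-\nu^{-1/2}$, then $t^{-1/2}\big(N_{\nu t}(t)-(\varrho\nu-\frac{\varrho}{1-\varrho})t\big)$ tends to a centered Gaussian with variance $\varrho(1-\varrho)\big(\nu-(1-\varrho)^{-2}\big)$.*

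Likewise, the flat data $H_0(x)=\lfloor(1-\rho)x\rfloor$, $x\ge-n$, give $f\equiv0$. Hence $\mathbb P(h_n(1,0)\le s)\to F_{GOE}(2^{2/3}s)$, by Johansson's variational formula [J2].

For the last result, start the label coupling at time $s$ with particles on the sites $k\ge j$, the particle at $k$ having label $k$. Let $G(j,s;k,t)$ be the displacement of particle $k$ at time $t$. With $j=\lfloor r_*^2ns+\rho\xi n^{2/3}x\rfloor$ and $k=\lfloor r_*^2nt+\rho\xi n^{2/3}y\rfloor$, put
$$\mathcal L_n(x,s;y,t)=\frac{\rho\, G(j,ns;k,nt)-(1-\rho)(k-j)-r_*n(t-s)}{\sigma n^{1/3}}.$$

**Theorem 2.6.** *Under (2.4), $\mathcal L_n\Rightarrow\mathcal L$ in finite dimensional distributions.*

### 2.4. KPZ Scaling Theory

For every $p$, the Bernoulli measure of density $\rho$ carries the current $j(\rho)=\rho/(1-\rho)$. Our constants satisfy $v=j'(\rho)$ and $\sigma^3=\frac12j''(\rho)\rho^2(1-\rho)^2$, as KPZ scaling theory predicts.

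For $p=p_b$, replacing $t$ by $t/(1-b)$ and $\nu$ by $\nu(1-b)$ in Corollary 2.5 gives [G, Theorem 2.4], with two corrections to the printed constants. The factor $b^{1/3}$ in $\sigma_\nu$ there should be absent. The Gaussian variance should carry $\varrho(1-\varrho)$ in place of $\varrho^2$. No result of [G] is used below. The KPZ equation is expected to appear when $1-b\asymp n^{-1/3}$. We do not treat that regime, which (2.4) misses by a logarithm.

## 3. Generator Comparison & Mean Height

### 3.1. Monotonicity & Time Reversal

Let $\Omega$ be the set of height functions on a box $\{0,\dots,L\}$. We add a *source* of rate $r\ge0$: at rate $r\bar p(g)$, a new particle enters from the left and goes to the $g$-th hole. This is the move $H\mapsto H^{0,g}$. The generator is
$$\mathcal A_p\psi(H)=\sum_{y\text{ particle}}\sum_gp(g)\big[\psi(H^{y,g})-\psi(H)\big]+r\sum_g\bar p(g)\big[\psi(H^{0,g})-\psi(H)\big].$$
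Let $P^p_t$ be its semigroup. The label coupling now includes the source clocks. Restrictions to different $L$ are consistent, and $r=0$ is the model of Section 2.1. We order height functions pointwise.

**Lemma 3.1.** *The label coupling preserves $H\le H'$, also if $H'$ has the larger source rate. For equal source rates it preserves $H(0)=H'(0)$.*

*Proof.* It suffices to show that a ring which raises $H$ at a site $x$ with $H(x)=H'(x)$ also raises $H'$ there. Let the ring be $(k,g)$, and let $y\le x$ be the position of particle $k$ in $H$. Write $N(z)=z-H(z)$, and define $N'$ likewise. Then $N'\le N$, $N'(0)<k$ and $N'(x)=N(x)\ge k$. So $H'$ has a particle with label $k$ at some $y'\in[y,x]$, and $H'(y')=y'-k\ge H(y)$. Hence $H'(x)<H'(y')+g$, as required.

For source rings use $H'(0)\ge H(0)$. Extra source rings only raise $H'$, and only source rings change the height at $0$. ∎

For $r>0$ let $\mu_r(H)=r^{\#\text{particles of }H}$. Call $F:\Omega\to\mathbb R$ *fiber increasing* if $F(H)\le F(H')$ whenever $H\le H'$ and $H(L)=H'(L)$. Define *fiber decreasing* similarly.

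**Lemma 3.2.** *Let $r>0$, and let $H_0$ have law $F\mu_r$. Write the law of $H_t$ as $F_t\mu_r$. If $F$ is fiber increasing, or fiber decreasing, or a function of $H(L)$, then so is $F_t$. In particular, independent occupation variables with odds $r$ (density $r/(1+r)$) are stationary.*

*Proof.* Let $\Theta H(x)=-H(L-x)$. We claim that the adjoint of $\mathcal A_p$ with respect to $\mu_r$ is $\Theta\mathcal A_p\Theta$.

Every jump has the form $H\to H'=H+\mathbf 1_{[y,z)}$, where $y$ is a particle or $0$, and $z>y$ is a hole or $L+1$. Let $j$ be the number of holes strictly between $y$ and $z$. There are four cases.

| case | rate | $\mu_r(H')/\mu_r(H)$ |
|---|---|---|
| $y\ge1,\ z\le L$ | $p(j+1)$ | $1$ |
| $y=0,\ z\le L$ | $r\bar p(j+1)$ | $r$ |
| $y\ge1,\ z=L+1$ | $\bar p(j+1)$ | $1/r$ |
| $y=0,\ z=L+1$ | $rT_p(j)$ | $1$ |

The jump $\Theta H'\to\Theta H$ has the same $j$, with the two middle cases exchanged. Thus
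$$\mu_r(H)\,\mathrm{rate}(H\to H')=\mu_r(H')\,\mathrm{rate}(\Theta H'\to\Theta H).$$
The total jump rates out of $H$ and $\Theta H$ agree. This proves the claim.

Consequently $F_t(H)=\mathbb E\,F(\Theta\tilde H_t)$, where $\tilde H$ is the $p$-process started from $\Theta H$. The map $\Theta$ reverses the order and exchanges the ends of the box. The lemma now follows from Lemma 3.1. ∎

### 3.2. The Comparison Inequality

**Proposition 3.3.** *Let $r>0$, and suppose $T_p(k)\le T_{p'}(k)$ for all $k\geq 1$. Let $\pi=F\mu_r$ be a finite measure with $F$ fiber increasing. Then $\pi P_t^{p'}\psi\le\pi P^p_t\psi$ for every bounded increasing $\psi$. If $F$ is fiber decreasing, the inequality is reversed.*

*Proof.* Put $H^{y,0}=H$ and $d_k(H,y)=\psi(H^{y,k})-\psi(H^{y,k-1})\ge0$. Define
$$a_k=\sum_H\pi(H)\Big(\sum_{y\text{ particle}}d_k(H,y)+r\big[\psi(H^{0,k})-\psi(H)\big]\Big).$$
This is constant for $k>L$. Since $\sum_k\bar p(k)=1$, summation by parts gives
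$$\pi\mathcal A_p\psi=\sum_{k\ge1}\bar p(k)a_k=a_1-\sum_{k\ge1}T_p(k)(a_k-a_{k+1}).\tag{3.1}$$

We show that $a_{k+1}\le a_k$. Consider pairs $(H,y)$ where $y$ is a particle or $0$, and give them weight $\mu_r(H)$ or $r\mu_r(H)$ respectively. If there is no hole to the right of $y$, then $d_{k+1}(H,y)=0$. Otherwise let $z$ be the first such hole, and let $H'=H^{y,1}$.

The map $(H,y)\mapsto(H',z)$ is a bijection onto the pairs in which $z$ is a particle of $H'$. Indeed, $y$ is recovered as the last hole of $H'$ before $z$, or as $0$ if there is none. The weight of $(H,y)$ equals $\mu_r(H')$. Also $(H')^{z,j}=H^{y,j+1}$ for $j\geq 0$, so $d_{k+1}(H,y)=d_k(H',z)$. Therefore
$$a_k-a_{k+1}=\sum_{(H',z)}\mu_r(H')\,d_k(H',z)\,\big[F(H')-F(H)\big].$$
This is nonnegative, because $H\le H'$ and $H(L)=H'(L)$.

By (3.1), $\pi(\mathcal A_p-\mathcal A_{p'})\psi\ge0$. The generators are bounded, so
$$\pi P^p_t\psi-\pi P_t^{p'}\psi=\int_0^t(\pi P^p_s)(\mathcal A_p-\mathcal A_{p'})(P^{p'}_{t-s}\psi)\,ds.$$
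The density of $\pi P_s^p$ is fiber increasing by Lemma 3.2, and $P_{t-s}^{p'}\psi$ is increasing by Lemma 3.1. So the integrand is nonnegative. For fiber decreasing $F$ all signs are reversed. ∎

### 3.3. Two-sided Bernoulli Data

The *$(r,r')$-system with kink $z$* has a source of rate $r$ and independent initial occupation variables. Their odds are $r$ at sites $\le z$ and $r'$ at sites $>z$. Let $\theta=r/r'\neq1$ and $c\in\mathbb Z$. Choose $H_0(z)$ independently, with $\mathbb P(H_0(z)=h)$ proportional to $\theta^h$, on $h\ge c$ if $r<r'$ and on $h\le c$ if $r>r'$. The resulting law $\pi^{r,r'}_{z,c}$ satisfies
$$\frac{\pi^{r,r'}_{z,c}(H)}{\mu_r(H)}\propto\begin{cases}\theta^{H(L)}\mathbf 1\{H(z)\ge c\},&r<r',\\ \theta^{H(L)}\mathbf 1\{H(z)\le c\},&r>r'.\end{cases}\tag{3.2}$$
The density is fiber increasing in the first case and fiber decreasing in the second.

**Lemma 3.4.** *For $p=p_b$, the cascades which cross the bond $(z,z+1)$ in the $(r,r')$-system form a Poisson process of rate $r$. To the right of $z$, the system is therefore an $(r,r')$-system on a box starting at $z$.*

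*Proof.* By induction it suffices to treat one site. Order its states as (empty, occupied). Split its generator into the transitions which emit a cascade and the rest:
$$E_1=\begin{pmatrix}rb&0\\1-b&r\end{pmatrix},\qquad E_0=\begin{pmatrix}-r&r(1-b)\\0&-(r+1-b)\end{pmatrix}.$$
The row vector $(1,r)$ is an eigenvector of both, with eigenvalues $r$ and $-r$. So $k$ emissions at given times in $[0,t]$, and no others, have probability density $r^ke^{-rt}$. The second assertion holds because the geometric law is memoryless. ∎

For a site $Y\ge z$ and a time $t$, let $M_b(r,r')=\mathbb E[H_t(Y)-H_0(z)]$ in the $(r,r')$-system with $p=p_b$. By Lemmas 3.2 and 3.4, $M_b(r,r)=rt+(Y-z)/(1+r)$. This does not depend on $b$, and we denote it by $M(r)$.

**Proposition 3.5.** *(a) If $r<r'$, then $M_b(r,r')\ge M_0(r,r')-K_b$.*

*(b) If $r>r'$, then $M_b(r,r')+M_b(r',r)\le M(r)+M(r')+2K_b$. Moreover, for $p=p_b$, the occupation variables of the $(r,r')$-system can be coupled to lie between those of the $(r',r')$- and $(r,r)$-systems.*

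Part (a) is proved in Appendix A and part (b) in Appendix B.

Let $r<r'$, let $p$ be $b$-dominated, and start from $\pi^{r,r'}_{z,c}$. Propositions 3.3 and 3.5(a) and Strassen's theorem give a coupling with
$$H_t^{p_b}\le H_t^p\le H_t^{p_0},\qquad\mathbb E\big[H^{p_0}_t(Y)-H_t^{p_b}(Y)\big]\le K_b\quad(Y\ge z).\tag{3.3}$$

**Proof of Theorem 2.2.** Take $z=c=0$ and $r'=\varrho/(1-\varrho)$ in (3.3), and let $r\to0$. For $\varrho=1$, let also $r'\to\infty$. On a finite box the laws and the means converge. Stochastic domination on all finite boxes implies it on the half line. ∎

The same limit in Lemma 3.2 shows that the law $\pi_t$ of the $p$-process started from step data ($\varrho=1$) satisfies, on every box $\{0,\dots,L\}$,
$$\pi_t(H)\le\pi_t(H')\quad\text{if }H\le H',\ H(0)=H'(0),\ H(L)=H'(L).\tag{3.4}$$

## 4. Asymptotics

Throughout this section we assume (2.4) and identify configurations with their rescalings (2.3). Rounding to the lattice changes rescaled quantities by $o(1)$, and we suppress it. By translation invariance, statements about starting time $0$ apply to any starting time. A *test function* is $\psi(h)=\Psi(h(y_1),\dots,h(y_m))$, with $\Psi:\mathbb R^m\to[0,1]$ increasing and Lipschitz. Put $Q_t\psi(f)=\mathbb E\,\psi(\mathfrak h_tf)$.

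Let $r_n(a)$ be the odds at which holes have density $1-\rho+a\sigma\xi^{-1}n^{-1/3}$. It decreases in $a$. Since $\rho(1-\rho)\xi=2\sigma^2$, Bernoulli data with odds $r_n(a)$ rescale to Brownian motion with variance $2$ and drift $a$.

The *wedge* at $(z,h)$ is the height function $x\mapsto h-(z-x)_+$, a translate of step data. Every $H$ lies above the wedge at $(z,H(z))$.

We deduce the limit theorems from the following four propositions, which are proved afterwards. In each of them $t>0$ is fixed.

**Proposition 4.1.** *If $f_n\to f$, then $\limsup\mathbb E\,\psi(h_n(t,\cdot))\le Q_t\psi(f)$. The same holds on a box $[-L_n,\infty)$, $L_n\ge n$, with a source of rate at most $r_n(-3A)$.*

**Proposition 4.2.** *If $f_n\to f$, then $\sup_xh_n(t,x)/(1+|x|)$ is bounded above in probability.*

**Proposition 4.3.** *From step data, $h_n(t,\cdot)\Rightarrow\mathcal L(0,0;\cdot,t)$ uniformly on compact sets.*

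**Proposition 4.4.** *If $f_n\to f$, then $\liminf\mathbb E\,\psi(h_n(t,\cdot))\ge Q_t\psi(f)$.*

**Proof of Theorem 2.4.** Propositions 4.1 and 4.4 give convergence of the finite dimensional distributions of $h_n(t,\cdot)$ for every $t$. We next prove tightness.

Fix a compact interval $J$ and $\eta>0$, and let $J_\delta\subset J$ be a grid of mesh $\delta^{2/3}$. By scaling and (2.2),
$$\varepsilon(\delta):=\mathbb P\Big(\min_{|y|\le\delta^{2/3}}\mathcal L(0,0;y,\delta)\le-\eta\Big)=o(\delta^{2/3}).$$
Place wedges under the configuration at time $t-\delta$, at all points of $J_\delta$. Place another at time $t$, at a maximizer of $h_n(t,\cdot)$ on $J$. Lemma 3.1, the Markov property and Proposition 4.3 give
$$\limsup_n\mathbb P\Big(\min_Jh_n(t,\cdot)<\min_{J_\delta}h_n(t-\delta,\cdot)-2\eta\Big)\le C\delta^{-2/3}\varepsilon(\delta),$$
$$\limsup_n\mathbb P\Big(\max_Jh_n(t,\cdot)>\max_{J_\delta}h_n(t+\delta,\cdot)+2\eta\Big)\le\varepsilon(\delta).$$

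Pass to a subsequence along which the values of $h_n(t,\cdot)$ at rational points, and its maxima and minima over rational intervals, converge jointly in law in $[-\infty,\infty]$. The limiting values extend to a continuous function $h$ with the law of $\mathfrak h_tf$. The limit of the maximum over $J$ is at least $\max_Jh$. Letting $\delta\to0$ and then $\eta\to0$ above shows that it is stochastically at most $\max_Jh$. So the two are equal almost surely. The same holds for minima. This controls the oscillation on short intervals and proves tightness.

For several times, argue by induction. By Proposition 4.2 and Skorokhod's representation along a subsequence, $h_n(t_j,\cdot)$ converges almost surely in the sense of Definition 2.3. Apply the Markov property and the result for one time. ∎

**Proof of Corollary 2.5.** In (a) and (b) take $n=t$ and $\rho=1-\nu^{-1/2}$. The variable in question is then $h_n(1,0)$. In (a), $f$ equals $0$ at the origin and $-\infty$ elsewhere, so the limit is $\mathcal L(0,0;0,1)$, whose law is $F_{GUE}$. In (b), $f$ is Brownian on $[0,\infty)$ and $-\infty$ elsewhere, and $\mathfrak h_1f(0)$ has law $F^2_{GOE}$ [BR, CLW].

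In (c) take $\rho=\varrho$ and move the origin to $(z,H_0(z))$, where $z=\lfloor(\nu-v)t\rfloor$. Theorem 2.4 gives
$$H_t(\nu t)=H_0(z)+(1-\varrho)(\nu t-z)+r_*t+O_{\mathbb P}(t^{1/3}).$$
Now apply the central limit theorem to $H_0(z)$. ∎

We will pass between sites and labels as follows. Let $u(k)$ be the position of particle $k$ minus $k$. Set $u(k)=-\infty$ below the smallest label and $u(k)=+\infty$ above the largest. Then $u(k)\ge h$ if and only if $H(k-1+h)\ge h$. Put
$$\hat u_n(t,x)=\frac{\rho\,u_{nt}(k)-(1-\rho)k-r_*nt}{\sigma n^{1/3}},\qquad k=r_*^2nt+\rho\xi n^{2/3}x.$$
Up to rounding, the equivalence becomes
$$\hat u_n(t,x)\ge a\iff h_n\Big(t,\,x+\frac{\sigma a}{\rho\xi}n^{-1/3}\Big)\ge a.\tag{4.1}$$

**Proof of Theorem 2.6.** By [DZ, Theorem 1.1], a random function on the rational points of $\mathbb R^4_\uparrow$ extends to a directed landscape if it has three properties:

- it satisfies the reverse triangle inequality;
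- its increments over disjoint time intervals are independent;
- from each fixed starting point, it has the multi-time laws of the KPZ fixed point started from a narrow wedge.

By the remark following that theorem, the rationals may be replaced by any countable dense set.

The label coupling is monotone and commutes with translating all particles while keeping their labels. Hence $G(j,s;k,t)+G(k,t;l,t')\le G(j,s;l,t')$, and $\mathcal L_n$ inherits this inequality. Disjoint time intervals use independent clocks. Theorem 2.4 and (4.1) give tightness and the third property in the limit. So every subsequential limit is $\mathcal L$. ∎

### 4.1. PushTASEP

For $p=p_0$, a ring of label $j$ replaces $u(k)$ by $\max(u(k),u(j)+1)$ for all $k\ge j$. So $G$ is last passage percolation across Poisson lines, and
$$u_t(k)=\max_{j\le k}\,[u_0(j)+G(j,0;k,t)].\tag{4.2}$$
This model converges to $\mathcal L$ in the hypograph topology [DV, Theorem 1.7]. Our coordinates differ from those of [DV] by the reflection $x\mapsto-x$ and by a shear which tends to the identity. Hence there is a coupling in which, almost surely,
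$$\limsup\mathcal L_n(q_n)\le\mathcal L(q)\quad\text{whenever }q_n\to q\in\mathbb R^4_\uparrow.\tag{4.3}$$
For deterministic $q_n\to q$ we also have the Tracy-Widom limit $\mathcal L_n(q_n)\Rightarrow\mathcal L(q)$ [J1, DV]. With (4.3), this forces $\mathcal L_n(q_n)\to\mathcal L(q)$ in probability.

**Lemma 4.5.** *Let $p=p_0$ and $f_n\to f$, and use this coupling.*

*(a) For each $y$, $(\mathfrak h_tf(y)-h_n(t,y))_+\to0$ in probability.*

*(b) Suppose the initial data are empty to the left of $-Cn^{2/3}$ and full to the right of $Cn^{2/3}$. Then almost surely $\limsup h_n(t,y_n)\le\mathfrak h_tf(y)$ whenever $y_n\to y$.*

*Proof.* (a) Fix $x$ with $f(x)>-\infty$. By Definition 2.3 and (4.1), there are deterministic $x_n\to x$ with $\liminf\hat u_n(0,x_n)\ge f(x)$. By (4.2),
$$\hat u_n(t,y_n)\ge f(x)+\mathcal L(x,0;y,t)-o_{\mathbb P}(1)$$
for every deterministic $y_n\to y$. Let $(x,f(x))$ range over a countable dense subset of the graph of $f$, and apply (4.1) for rational $a$.

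(b) Suppose $h_n(t,y_n)\ge a$ along a subsequence. By (4.1), $\hat u_n(t,y_n')\ge a-o(1)$ for some $y'_n\to y$. The function $u_0$ equals $-\infty$ to the left of a window of labels of size $O(n^{2/3})$ around $0$, and is constant to its right. Also $G$ decreases in $j$. So (4.2) has a maximizer whose rescaled location $x_n$ is bounded, and we may assume $x_n\to x$. By (4.1) and Definition 2.3, $\limsup\hat u_n(0,x_n)\le f(x)$. Now (4.3) gives $a\le f(x)+\mathcal L(x,0;y,t)$. ∎

PushTASEP can also be built from rate one clocks attached to sites. A ring at $y$ replaces $H(x)$ by $\max(H(x),H(y-1)+1)$ for all $x\ge y$. Fix a site $Y=vnt+O(n^{2/3})$. Let $\Gamma(x,s)$ be the largest number of rings in a chain with increasing times in $(s,nt]$ and strictly increasing sites in $(x,Y]$. Let $Z$ be the largest $x\le Y$ with $H_{nt}(Y)=H_0(x)+\Gamma(x,0)$, and let $Z=-\infty$ if there is none.

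**Lemma 4.6.** *Fix $a>a'$, and let $r=r_n(a)$ and $r'=r_n(a')$. There are $c,C>0$ such that the following hold for each large $R$ and all sufficiently large $n$.*

*(a) In the PushTASEP $(r,r)$-system on $[-L_n,\infty)$, $L_n\geq n$, we have $\mathbb P(|Z|>R\xi n^{2/3})\le Ce^{-cR^3}$.*

*(b) For the kink $z=R\xi n^{2/3}$, site $Y$ and time $nt$, we have $M(r)-M_0(r,r')\le Cn^{1/3}e^{-cR^3}$.*

The proof is in Appendix C.

### 4.2. Proofs of Propositions 4.1 and 4.2: Upper Bounds

**Proof of Proposition 4.1.** The first assertion is a case of the second: take the source rate $0$, and $-L_n$ to the left of all particles. Put
$$r=r_n(-3A),\qquad r^+=r_n(-3A-2),\qquad r^-=r_n(3A),$$
so that $r^-<r<r^+$. For the processes with source rate $r$, let $U_n(H)$ and $U^0_n(H)$ be the expectations of $\psi(h_n(t,\cdot))$ started from $H$, under $p^{(n)}$ and $p_0$ respectively. Both are increasing. Put $D_n=U_n^0-U_n$. By Lemma 3.1 it suffices to bound $U_n(f_n)$.

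*Step 1: random data above $f_n$.* For $\lambda\ge2A$ let
$$f^\lambda(x)=\max\Big(\sup_{x'}\,[f(x')-\lambda|x-x'|],\ 2A|x|-\lambda\Big).$$
This function is Lipschitz and equals $2A|x|-\lambda$ for large $|x|$. It decreases to $f$ as $\lambda\to\infty$, so $\mathfrak h_tf^\lambda\downarrow\mathfrak h_tf$ by (2.2). Fix $\lambda$ and $\eta>0$. By Definition 2.3, $f_n\le f^\lambda+\eta$ for large $n$.

Let $R$ be large, and let $(z,c)$ be the lattice point which rescales to $(R,f^\lambda(R))$. Let $B_n^{\wedge}$ have law $\pi^{r,r^+}_{z,c}$. Let $B_n$ and $B_n^\vee$ agree with it up to $z$, and have odds $r$ and $r^-$ beyond $z$. Couple them so that $B_n^\wedge\le B_n\le B_n^\vee$. Then $B_n$ converges to a Brownian motion $B$ with drift $-3A$. Its height is fixed by letting $B(R)-f^\lambda(R)$ be an independent exponential variable of mean one.

Let $E_n$ be the event that $f^\lambda+\eta<B_n<f^\lambda+3\eta$ on $[-R,R]$. Let $E$ be the same event for $B$. Its boundary is null, so $\mathbb P(E_n)\to\mathbb P(E)$. The Markov property on unit intervals gives $\mathbb P(E)\ge e^{-CR}$. Here and in Steps 2 and 4, constants do not depend on $R$.

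On $E_n$ we have $B_n^\vee(\pm R)\ge2AR-\lambda$. Outside $[-R,R]$, the walk $B_n^\vee$ has outward drift $3A$, and its increments there are independent of $E_n$. So, given $E_n$, it stays above $A(1+|x|)$ there except with probability $\varepsilon_R$, where $\varepsilon_R\to0$ as $R\to\infty$, uniformly in large $n$. Therefore
$$U_n(f_n)\le\mathbb E[U_n(B_n^\vee)\mid E_n]+\varepsilon_R.\tag{4.4}$$

*Step 2: replacing $B_n^\vee$ by $B_n^\wedge$.* Let $Y$ be a site on which $\psi$ depends. By (3.2) and Proposition 3.3, changing $p^{(n)}$ to $p_{b_n}$ raises the mean height of the $(r,r^-)$-system. It lowers that of the $(r,r^+)$-system. So the mean heights at $Y$ started from $B_n^\vee$ and $B_n^\wedge$ differ by at most $M_{b_n}(r,r^-)-M_{b_n}(r,r^+)$. By Proposition 3.5 this is at most
$$[M(r^-)-M_0(r^-,r)]+[M(r)-M_0(r,r^+)]+4K_{b_n}.$$
The two evolutions are ordered and $\Psi$ is Lipschitz. So $U_n(B_n^\vee)-U_n(B_n^\wedge)\ge0$, and Lemma 4.6(b) and (2.4) give
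$$\limsup_n\mathbb E[U_n(B_n^\vee)-U_n(B_n^\wedge)]\le Ce^{-cR^3}.\tag{4.5}$$

*Step 3: replacing $p^{(n)}$ by $p_0$.* We claim that, for fixed $R$,
$$\mathbb E[D_n(B_n^\wedge);E_n]\to0.\tag{4.6}$$
Cut the box at a site $L$ beyond all the sites $Y$. Let $\theta=r/r^+$. Let $\Lambda$ be the multiple of $\theta^{H(L)}\mu_r$ whose restriction to $\{H(z)\ge c\}$ is the law of $B_n^\wedge$.

Let $(z',c')$ be a lattice point with bounded rescaled coordinates. By (3.2), the restriction of $\Lambda$ to $\{H(z')\ge c'\}$ is a multiple of $\pi^{r,r^+}_{z',c'}$. Its mass is $\mathbb E\,\theta^{c'-c-H(z')+H(z)}$, where $H=B_n^\wedge$. The mass is bounded in $n$. Indeed, $\log\theta=O(n^{-1/3})$, and the exponent is a shifted binomial variable, up to sign, with mean $O(n^{1/3})$ and $O(n^{2/3})$ trials. Hence (3.3) gives
$$\Lambda\big(D_n\mathbf 1\{H(z')\ge c'\}\big)=O(K_{b_n}n^{-1/3})\to0.\tag{4.7}$$

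Next impose the constraint of $E_n$ only on a fixed finite grid containing $R$. This gives an event $\mathcal B=\{c_i\le H(z_i)<c_i'\text{ for all }i\}$, contained in $\{H(z)\ge c\}$. Put
$$\Phi=\sum_i\big(\mathbf 1\{H(z_i)\ge c_i\}+\mathbf 1\{H(z_i)\ge c_i'\}\big).$$
If raising $H$ changes $\mathbf 1_{\mathcal B}$, then $\Phi$ goes up by at least one. So both $\Phi+\mathbf 1_{\mathcal B}$ and $\Phi-\mathbf 1_{\mathcal B}$ are nonnegative and increasing. Proposition 3.3, applied to the measures $(\Phi\pm\mathbf 1_{\mathcal B})\Lambda$, gives
$$|\Lambda(D_n\mathbf 1_{\mathcal B})|\le\Lambda(D_n\Phi).$$
This tends to $0$ by (4.7). Finally $|D_n|\le1$, and $\limsup_n\mathbb P(\mathcal B\setminus E_n)\to0$ as the grid is refined. This proves (4.6).

*Step 4: conclusion.* Combine (4.4)–(4.6) with $U_n^0(B_n^\wedge)\le U_n^0(B_n)$ to get
$$\limsup_nU_n(f_n)\le\limsup_n\mathbb E[U_n^0(B_n)\mid E_n]+\varepsilon_R+Ce^{CR-cR^3}.$$
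Keep the heights of $B_n$ on $[-R',R']$, empty the sites to the left, fill those to the right, and remove the source. With site clocks, this does not lower $H_{nt}(Y)$ when $|Z|\le R'\xi n^{2/3}$. Apply Lemma 4.5(b) to the truncated data, using Skorokhod's representation. Then let $R'\to\infty$, using Lemma 4.6(a). This shows that the first term on the right is at most $\mathbb E[Q_t\psi(B)\mid E]$.

Now let $R\to\infty$. Given $E$, we have $B\le f^\lambda+3\eta$ on $[-R,R]$, and $B(x)\le5A|x|$ outside with probability tending to one. By (2.2), the region $|x|>R$ does not contribute in the limit. Hence $\limsup U_n(f_n)\le Q_t\psi(f^\lambda+3\eta)$. Let $\eta\to0$ and $\lambda\to\infty$. ∎

**Proof of Proposition 4.2.** Work on $[-L_n,\infty)$, with $L_n\ge n$ and all particles inside. To the left of this box, $h_n(t,\cdot)$ is smaller than at its left end.

Let $r=r_n(-2A)$ and $r'=r_n(2A)$. If the rescaled value of $c$ is a large constant, a sample of $\pi^{r,r'}_{0,c}$ lies above $f_n$ with probability close to one. By Lemma 3.1 and Proposition 3.3, it suffices to prove the claim for the $p_{b_n}$-process started from this law, with source rate $r$.

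For that process, $h_n(t,0)$ is bounded above in probability, by Proposition 4.1 applied conditionally on the initial data. By Proposition 3.5(b) and Lemma 3.2, the increments of $h_n(t,\cdot)$ lie between those of two rescaled random walks with drifts $\pm2A$. So $\sup_x|h_n(t,x)-h_n(t,0)|/(1+|x|)$ is tight. ∎

### 4.3. Proof of Proposition 4.3: Step Data

Join the coupling of Theorem 2.2 to that of Lemma 4.5. By (2.4), $h_n(t,y)\to\mathcal L(0,0;y,t)$ in probability for each $y$. The upper bound holds uniformly on compact sets, because $H^p\le H^{p_0}$. It remains to exclude dips between the points of a grid of mesh $\delta$.

Condition on $H_{nt}$ outside the interior of one grid interval. By (3.4), the conditional law has an increasing density with respect to the uniform law on paths with the given endpoints. These paths form a distributive lattice. So, by the FKG inequality, the conditional law dominates the uniform one.

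A uniform path with $l$ steps falls more than $s$ below its chord with probability at most $Ce^{-cs^2/l}$. This is the maximal inequality for sampling without replacement [S], applied to each half of the path. So a rescaled dip of depth $\eta$ somewhere in a compact interval has probability at most $C\delta^{-1}e^{-c\eta^2/\delta}$. This tends to $0$ with $\delta$. ∎

### 4.4. Proof of Proposition 4.4: Lower Bound

Choose distinct $x_1,\dots,x_k$ with $a_i=f(x_i)>-\infty$. Let $\hat f$ equal $a_i$ at $x_i$ and $-\infty$ elsewhere. Since $Q_t\psi(f)$ is the supremum of $Q_t\psi(\hat f)$ over such choices, it suffices to prove the bound with $\hat f$ on the right side.

Place wedges under $f_n$ at points which converge to $(x_i,a_i)$, and run them in the label coupling up to a small rescaled time $\delta$. Let $W_n$ be the evolution of the first wedge at that time. Then $W_n\le h_n(\delta,\cdot)$.

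Fix $\eta>0$. By Proposition 4.3, we can choose $\delta\le\eta$, then short disjoint intervals $J_i$ centered at $x_i$, and then $C_0$, so that the following event has probability at least $1-\eta$ for large $n$:
$$\mathcal E_n=\Big\{h_n(\delta,\cdot)\ge a_i-\eta,\quad|W_n|\le C_0,\quad|W_n-W_n(x_i)|\le\eta\quad\text{on each }J_i\Big\}.$$
Define $U_n$, $U_n^0$ and $D_n=U_n^0-U_n$ as before, but for the evolution from time $\delta$ to time $t$, without a source.

*Step 1: $D_n(W_n)\to0$ in probability.* By Propositions 4.2 and 4.3 and Skorokhod's representation along subsequences, we may assume that $W_n\to W$ almost surely in the sense of Definition 2.3. Here $W$ has the law of $a_1+\mathcal L(x_1,0;\cdot,\delta)$.

Proposition 4.1 gives $\limsup U_n(W_n)\le Q_{t-\delta}\psi(W)$. Proposition 4.3 at time $t$ and the composition law give $\mathbb E\,U_n(W_n)\to\mathbb E\,Q_{t-\delta}\psi(W)$. Hence $U_n(W_n)\to Q_{t-\delta}\psi(W)$ in $L^1$. The same argument applies to $U_n^0$.

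*Step 2: adding peaks.* Fix $\mathbf c\in[0,\infty)^k$, and let $m_i=\lfloor c_i\sigma n^{1/3}\rfloor$. For each $i$, remove $m_i$ uniformly chosen particles of $W_n$ from the left half of $J_i$, and fill $m_i$ uniformly chosen holes in the right half. Call the result $W_n^{\mathbf c}$. It agrees with $W_n$ outside the $J_i$. On $J_i$ we have $0\le W_n^{\mathbf c}-W_n\le c_i$, and the difference at $x_i$ is $c_i-o(1)$.

Let $\mathcal G$ be the set of configurations bounded by $C_0$ in absolute value on all $J_i$. For these, each half of $J_i$ has $l\asymp n^{2/3}$ sites and $\rho l+O(n^{1/3})$ particles. In particular the operation is possible for large $n$. Let $\kappa(H,H')$ be its transition probability. Counting the preimages of $H'$ gives
$$\sum_{H\in\mathcal G}\kappa(H,H')\le\prod_i\frac{\binom{(1-\rho)l+Cn^{1/3}}{m_i}\binom{\rho l+Cn^{1/3}}{m_i}}{\binom{\rho l-Cn^{1/3}}{m_i}\binom{(1-\rho)l-Cn^{1/3}}{m_i}}\le\prod_i(1+C'n^{-1/3})^{2m_i}\le C''.$$
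Every preimage lies below $H'$ and has the same endpoints. So (3.4) gives
$$\mathbb P(W_n^{\mathbf c}=H',\ W_n\in\mathcal G)\le C''\,\mathbb P(W_n=H').$$
By Step 1, $D_n(W_n^{\mathbf c})\mathbf 1\{W_n\in\mathcal G\}\to0$ in probability.

*Step 3: conclusion.* On $\mathcal E_n$, let $c_i$ be the largest multiple of $\eta$ not exceeding $(a_i-2\eta-W_n(x_i))_+$. This random $\mathbf c$ takes values in a fixed finite set, so the conclusion of Step 2 applies to it. On $\mathcal E_n$ we have
$$W_n^{\mathbf c}\le h_n(\delta,\cdot)\ \text{ everywhere},\qquad W_n^{\mathbf c}(x_i)\ge a_i-4\eta.$$
In particular $W_n^{\mathbf c}$ lies above the maximum $\hat f_n$ of the wedges at the rescaled points $(x_i,a_i-4\eta)$. By monotonicity,
$$\mathbb E\,\psi(h_n(t,\cdot))\ge\mathbb E[U_n(W_n^{\mathbf c});\mathcal E_n]=\mathbb E[U^0_n(W_n^{\mathbf c});\mathcal E_n]-o(1)\ge(1-\eta)U_n^0(\hat f_n)-o(1).$$
By Lemma 4.5(a), $\liminf U_n^0(\hat f_n)\ge Q_{t-\delta}\psi(\hat f-4\eta)$. Let $\eta\to0$. ∎

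## Appendix A. Laplace Transform

We prove Proposition 3.5(a). By Lemma 3.4 we may take $z=0$ and $H_0(0)=0$. Let $0<b<1$ and $\theta=r/r'<1$.

Let $P_\lambda,Q_\lambda$ be the Hall-Littlewood functions with parameter $b$, and $s_\lambda$ the Schur functions [M]. Write $\ell(\lambda)=\lambda'_1$ for the length of $\lambda$, and $\Pi(\mathsf X;\mathsf Y)=\sum_\lambda P_\lambda(\mathsf X)Q_\lambda(\mathsf Y)$. Let $\mathrm{HL}(\mathsf X,\mathsf Y)$ and $\mathrm{S}(\mathsf X,\mathsf Y)$ be the laws proportional to $P_\lambda(\mathsf X)Q_\lambda(\mathsf Y)$ and $s_\lambda(\mathsf X)s_\lambda(\mathsf Y)$.

*Step 1: the six vertex model.* Take positive $\alpha_i,\gamma_j$ with $\alpha_i\gamma_j<1$. Define a field $\ell(i,j)$, zero on the axes, as follows. Let $l=\ell(i-1,j-1)$ and $w=\alpha_i\gamma_j$, and look at $\ell(i-1,j)$ and $\ell(i,j-1)$.

- If both equal $l$, then $\ell(i,j)=l+1$ with probability $(1-b)w/(1-bw)$, and $\ell(i,j)=l$ otherwise.
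- If exactly one equals $l+1$, then $\ell(i,j)=l+1$.
- If both equal $l+1$, then $\ell(i,j)=l+2$ with probability $b(1-w)/(1-bw)$, and $\ell(i,j)=l+1$ otherwise.

This is the height function of the stochastic six vertex model. By [BBW], its values along any down-right path have the joint law of the lengths in the corresponding Hall-Littlewood process.

Take the alphabets $(\alpha_i)=(\mathsf A,1^Y)$ and $(\gamma_j)=(\mathsf B,\gamma^m)$, where $\mathsf A,\mathsf B$ are finite and $\gamma=t/m<1$. Apply the theorem once at the top right corner. Apply it again to the path which runs along the left and bottom sides of the last $Y\times m$ rectangle. For every $N$ we get
$$\sum_{\ell(\lambda)=N}P_\lambda(\mathsf A,1^Y)Q_\lambda(\mathsf B,\gamma^m)=\Pi(1^Y;\gamma^m)\sum\mathsf W\cdot\mathbb P(N\mid\text{lengths}),\tag{A.1}$$
$$\mathsf W=P_{\nu^m}(\mathsf A)\prod_{j=1}^mQ_{\nu^j/\nu^{j-1}}(\gamma)\prod_{i=1}^YP_{\mu^i/\mu^{i-1}}(1)\;Q_{\mu^Y}(\mathsf B).$$
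The sum is over $\nu^m\supset\dots\supset\nu^0=\mu^0\subset\dots\subset\mu^Y$. The last factor in (A.1) is the probability that the rules above produce $N$ at the corner, given the lengths of these partitions as boundary values.

*Step 2: Bernoulli boundary values.* Identity (A.1) holds for any number of small positive variables in $\mathsf A$ and $\mathsf B$. So it holds degree by degree in symmetric functions, and we may apply any nonnegative specializations.

Let $\mathsf d_\beta$ send the $k$-th power sum to $(-1)^{k-1}\beta^k/(1-b^k)$. Then $\Pi(\mathsf X;\mathsf d_\beta)=\prod_i(1+\beta x_i)$. Since $P_{(1^k)}=e_k$, only one-column partitions survive, with
$$Q_{(1^k)}(\mathsf d_\beta)=\beta^k,\qquad P_{(1^k)}(\mathsf d_\beta)=\beta^k/(b;b)_k.$$
Take $\mathsf A=\mathsf d_r$ and $\mathsf B=\mathsf d_{1/r'}$. Write $\nu^j=(1^{k_j})$ and $\mu^i=(1^{l_i})$, with $k_0=l_0=\chi$. All increments lie in $\{0,1\}$, and
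$$\mathsf W=\frac{\theta^\chi}{(b;b)_\chi}\prod_j(r\gamma)^{k_j-k_{j-1}}\prod_i(1/r')^{l_i-l_{i-1}}.$$
So the boundary increments are independent Bernoulli variables. They are independent of $\chi=\chi_b$, which has mean $\sum_{i\ge0}\theta b^i/(1-\theta b^i)$.

Let $\mathsf H_b$ be the corner value minus $\chi_b$. Put $\mathsf X_b=(\mathsf d_r,1^Y)$ and $\mathsf Y_b=(\mathsf d_{1/r'},\gamma^m)$. We have shown that
$$\mathsf H_b+\chi_b\overset d=\ell(\lambda),\qquad\lambda\sim\mathrm{HL}(\mathsf X_b,\mathsf Y_b).\tag{A.2}$$
By continuity this holds at $b=0$ too, where the measure is $\mathrm S(\mathsf X_0,\mathsf Y_0)$.

Regard $j$ as time. The initial holes have odds $1/r'$, and one step has transition matrix $I+\gamma\mathcal A_{p_b}+O(\gamma^2)$, with source rate $r$. Also $0\le\mathsf H_b\le Y+k_m-k_0$. Hence $\mathbb E\,\mathsf H_b\to M_b(r,r')$ as $m\to\infty$.

*Step 3: comparison with a Schur measure.* Consider the Macdonald measure with parameters $(q,b)$ and finite alphabets $\mathsf X,\mathsf Y$, where $\mathsf X$ has $d$ variables. By [Bor, Section 3], the expectation of $\prod_{i=1}^d(1+\zeta q^{\lambda_i}b^{d-i})$ does not depend on $q$.

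Compare $q=0$ with $q=b$, divide by $\prod_{j\ge0}(1+\zeta b^j)$, and set $\zeta=b^{s-d}$. The complement of $\{\lambda_i+d-i\}_{i\le d}$ in $\mathbb Z_{\ge0}$ is $\{d+j-\lambda'_{j+1}\}_{j\ge0}$. So for real $s$,
$$\mathbb E_{\mathrm{HL}(\mathsf X,\mathsf Y)}\prod_{j\ge0}\frac1{1+b^{s+j-\ell(\lambda)}}=\mathbb E_{\mathrm S(\mathsf X,\mathsf Y)}\prod_{j\ge0}\frac1{1+b^{s+j-\lambda'_{j+1}}}.\tag{A.3}$$
Neither observable involves $d$. After clearing the normalizations, (A.3) is again an identity of symmetric functions, degree by degree.

For Schur functions, $\mathsf d_\beta$ is the nonnegative specialization with dual variables $\beta,\beta b,\beta b^2,\dots$. Both normalizations are finite because $\theta,\gamma<1$. So (A.3) holds for $(\mathsf X_b,\mathsf Y_b)$. This pair arises from $(\mathsf X_0,\mathsf Y_0)$ by adding dual variables. By the branching rule, $\mathrm S(\mathsf X_b,\mathsf Y_b)$ therefore dominates $\mathrm S(\mathsf X_0,\mathsf Y_0)$ for the inclusion order.

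Let $\tau$ and $\tau_0$ be independent of everything else, with distribution functions $\prod_{j\ge0}(1+b^{s+j})^{-1}$ and $(1+b^s)^{-1}$. Keep only the factor $j=0$ on the right of (A.3). With (A.2), this gives
$$\mathbb P(\mathsf H_b+\chi_b+\tau\le s)\le\mathbb P(\mathsf H_0+\chi_0+\tau_0\le s).$$
Since $\mathbb E\tau_0=0$, we get $\mathbb E\mathsf H_0-\mathbb E\mathsf H_b\le\mathbb E\tau+\mathbb E\chi_b-\mathbb E\chi_0$.

From $\mathbb P(\tau>s)\le b^s/(1-b)$ and $1-b^i\ge i(1-b)b^{(i-1)/2}$,
$$\mathbb E\tau\le\frac{1+\log\frac1{1-b}}{\log(1/b)},\qquad\mathbb E\chi_b-\mathbb E\chi_0\le\sum_{i\ge1}\frac{b^i}{1-b^i}\le\frac1{1-b}\log\frac2{1-b}.$$
Each bound is at most $K_b/2$. Letting $m\to\infty$ completes the proof. ∎

## Appendix B. Second Class Particles

We prove Proposition 3.5(b), using colored HL-PushTASEP. Each site has a color, with $0$ for a hole, and rings at rate $1-b$. At a ring its content starts moving right, and the site becomes $0$. When the mover reaches a site of lower color, the two are exchanged with probability $1-b$. In all other cases the mover passes on.

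For each threshold, the colors above it form a $p_b$-process. Give color $2$ to the particles of the $(r',r')$-system, and color $1$ to the additional particles of the $(r,r)$-system. The sources of these colors have rates $r'$ and $r-r'$. Split color $1$ further into *high* and *low*. Then color $2$ together with the high particles is again a $p_b$-process. Declaring high the injected particles and those starting at sites $\le z$ gives the $(r,r')$-system. This proves the second assertion.

For the inequality, take $z=0$, $L=Y$ and $H_0(0)=0$. Number the particles of color $1$ from left to right. Those initially present get $1,\dots,n_0$, and the injected ones get $0,-1,\dots$. The numbers keep their order: when mover $k$ meets resident $k+1$, the one which stays is called $k$. Let $n_t$ be the largest number which has not left the box by time $t$. With all heights evaluated at site $Y$ and time $t$,
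$$H^{r,r}=H^{r',r'}-n_t.$$

Condition on the evolution of the colors $0,1,2$. The marks high and low change only at meetings. At a meeting of $k$ and $k+1$, the pair (high, low) becomes (low, high) with probability $b$. The pair (low, high) always becomes (high, low).

Start with $k$ high exactly when $k>0$. This gives the $(r',r)$-system. At most $\min(n_0,n_0-n_t)$ high particles have left the box, so
$$H^{r',r}\le H^{r',r'}-(n_t)_+.$$
Start instead with $k$ high exactly when $k\le0$. This gives the $(r,r')$-system. If $\mathsf D$ counts the high marks among $k>0$ at time $t$, then
$$H^{r,r'}\le H^{r',r'}+(-n_t)_++\mathsf D.$$
Adding the two bounds gives $M_b(r,r')+M_b(r',r)\le M(r)+M(r')+\mathbb E\,\mathsf D$.

For a marking $\omega$ which differs from the second initial marking in finitely many places, put
$$\mathsf w(\omega)=\prod_{k>0\text{ high}}b^k\prod_{k\le0\text{ low}}b^{-k}.$$
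Changing (high, low) to (low, high) at neighboring numbers multiplies $\mathsf w$ by $b$. So $\mathsf w$ is reversible for every meeting. The initial marking has weight $1$, so the probability of $\omega$ at time $t$ is at most $\mathsf w(\omega)$. Hence
$$\mathbb E\,e^{\mathsf D}\le\prod_{k\ge1}(1+eb^k)\prod_{k\ge0}(1+b^k)\le e^{4/(1-b)}.$$
By Jensen's inequality, $\mathbb E\,\mathsf D\le4/(1-b)\le2K_b$. ∎

## Appendix C. Exit Points

We prove Lemma 4.6. Fix a site $x\in[-n,Y]$ and normalize $H_0(x)=0$. Then $H_{nt}(Y)=\max(V,I)$, where
$$V=\max_{0\le s\le nt}[H_s(x)+\Gamma(x,s)],\qquad I=\max_{x\le x'\le Y}[H_0(x')+\Gamma(x',0)].$$
If $Z\ge x$ then $I\ge V$, and if $Z<x$ then $V\ge I$.

By Lemma 3.4, $s\mapsto H_s(x)$ is a Poisson process, independent of the data and clocks to the right of $x$. Give it rate $e^{w_1}$, give the sites to the right of $x$ odds $e^{w_2}$, and call the resulting height $H^{w_1,w_2}$. Couple these systems so that $V$ increases in $w_1$ and $I$ decreases in $w_2$. Put
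$$\varphi(w)=nt\,e^w-(Y-x)\log(1+e^{-w}).$$
Change the initial odds from $e^{w_2}$ to $e^{w_1}$. Under the new law, $H_{nt}(Y)-H_0(Y)$ is Poisson with mean $nte^{w_1}$, by Lemma 3.4. This gives
$$\mathbb E\exp\big((w_2-w_1)H^{w_1,w_2}\big)=e^{\varphi(w_2)-\varphi(w_1)}.\tag{C.1}$$

Let $w=\log r$ and $\kappa>0$. If $I\ge V$ at the parameters $(w,w)$, then $H^{w-2\kappa,w-\kappa}=H^{w,w-\kappa}$. By Cauchy-Schwarz and (C.1),
$$\mathbb P(Z\ge x)^2\le\mathbb Ee^{\kappa H^{w-2\kappa,w-\kappa}}\;\mathbb Ee^{-\kappa H^{w,w-\kappa}}=e^{-[\varphi(w)-2\varphi(w-\kappa)+\varphi(w-2\kappa)]}.$$
If $V\ge I$, then $H^{w+\kappa,w+2\kappa}=H^{w+\kappa,w}$. In the same way,
$$\mathbb P(Z<x)^2\le e^{\varphi(w)-2\varphi(w+\kappa)+\varphi(w+2\kappa)}.$$

Since $Y=(1+r)^2nt+O(n^{2/3})$, for $|w'-w|\le2\kappa\le1$ we have
$$e^{-w'}\varphi''(w')=nt-\frac{Y-x}{(1+e^{w'})^2}=\frac x{(1+r)^2}+O(n^{2/3}+\kappa n).$$
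Take $\kappa=c_0|x|/n$ with $c_0$ small. For $|x|\ge Cn^{2/3}$, $\varphi''(w')$ has the sign of $x$ and size at least $c|x|$. So $\mathbb P(Z\ge x)\le e^{-cx^3/n^2}$ for positive such $x$, and $\mathbb P(Z<x)\le e^{-c|x|^3/n^2}$ for negative such $x$. This proves (a).

For (b), obtain the $(r,r')$-system from the $(r,r)$-system by filling each hole to the right of $z$ independently, with a probability of order $n^{-1/3}$. The height $H_{nt}(Y)$ drops by at most the number of filled holes in $(z,Z]$. Therefore
$$M(r)-M_0(r,r')\le Cn^{-1/3}\sum_{x>z}\mathbb P(Z\ge x)\le Cn^{1/3}e^{-cR^3}.\qquad∎$$
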